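\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[mathscr]{eucal}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Einf}{\mathbb{E}_\infty}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
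\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\Vect}{\mathscr{V}\mathrm{ect}}
\newcommand{\Germ}{\mathscr{G}\mathrm{erm}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\cofib}{\operatorname{cofib}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\MS}{\mathrm{MS}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Corr}{\mathrm{Corr}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\fet}{\textup{f\'et}}
\newcommand{\fsyn}{\mathrm{fsyn}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\qf}{\mathrm{qf}}
\newcommand{\cl}{\mathrm{cl}}
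\newcommand{\mot}{\mathrm{mot}}
\newcommand{\id}{\mathrm{id}}

\title{Transfers and Thom spectra without $\mathbb{A}^1$-invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\MS_S$ be the $\infty$-category of non-$\A^1$-invariant motivic spectra over a qcqs derived scheme $S$.
We prove that motivic spectra with finite syntomic transfers are exactly the modules over algebraic cobordism, and that every motivic spectrum has unique finite \'etale transfers.
The reconstruction theorem for framed transfers fails over every nonempty base, and we find its correct form: motivic spectra with framed transfers are the modules over the suspension spectrum of the stack of framed two-term complexes.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In algebraic topology, every spectrum has transfers along finite coverings, and complex cobordism is universal among theories with transfers along complex oriented maps \cite{Qui}.
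In $\A^1$-homotopy theory these facts take the form of equivalences
\[
	\SH^\fr(S)\simeq\SH(S),\qquad \SH^\fsyn(S)\simeq\Mod_\MGL(\SH(S)),
\]
whose left sides are the $\infty$-categories of motivic spectra with framed and with finite syntomic transfers.
The first is the reconstruction theorem of \cite{EHKSYa,Hoy}, which rests on the work of Garkusha and Panin \cite{GP}.
The second is the main theorem of \cite{EHKSYb}.
This paper determines what becomes of both when $\A^1$-invariance is dropped.

The question goes back to the beginning of the non-$\A^1$-invariant theory.
Guided by the second equivalence, Annala and Iwasa \cite{AIa} proposed to define algebraic cobordism as the initial theory with transfers.
The $\infty$-category $\MS_S$ of motivic spectra and the Thom spectrum $\MGL\in\MS_S$ were later constructed without transfers \cite{AIb,AHIa,AHIb}: one takes Nisnevich sheaves of spectra on $\Sm_S$, imposes blowup excision, and inverts $\PP^1$.
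The same steps applied to finite \'etale, finite syntomic, or framed correspondences give $\infty$-categories $\MS_S^\fet$, $\MS^\fsyn_S$, and $\MS^\fr_S$, cf.\ Definition \ref{def:ms}.
Our first result says that transfers do characterize cobordism.

\begin{thm}[Corollary \ref{cor:mgl}]\label{thm0:mgl}
For every qcqs derived scheme $S$, there are symmetric monoidal equivalences
\[
	\MS^\fsyn_S\simeq\Mod_\MGL(\MS_S),\qquad \MS_S^\fet\simeq\MS_S.
\]
\end{thm}

Framed transfers behave differently.
Let $\sL$ be the stack of perfect complexes of rank $0$ and Tor-amplitude in $[0,1]$, and let $\sL^\fr$ be the fiber of the map from $\sL$ to algebraic $K$-theory.
Both are $\Einf$-monoids under direct sum.

\begin{thm}[Corollary \ref{cor:fr}]\label{thm0:fr}
For every qcqs derived scheme $S$, there are symmetric monoidal equivalences
\[
	\MS^\fr_S\simeq\Mod_{\Sigma^\infty_{\PP^1}\sL^\fr_+}(\MS_S)\simeq\MS_S\times\Mod_N(\MS_S),
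\]
where $N$ is an $\Einf$-algebra with $L_{\A^1}N=0$.
If $S$ is nonempty, then $N\ne0$, and the functor $\MS_S\to\MS^\fr_S$ is not an equivalence.
\end{thm}

The reason for the failure is the Jacobian.
A framing of a finite syntomic morphism $Z\to X$ turns its Jacobian determinant into a function on $Z$, which can be inserted into the transfers of a theory such as Hodge cohomology.
An $\A^1$-invariant theory does not see this function.

Both theorems are cases of one statement.
For $\beta\in\{\fet,\fsyn,\fr\}$, the cotangent complex of a morphism of type $\beta$ is a point of a stack $\sL^\beta$, namely the point, $\sL$, or $\sL^\fr$.
Let $M\beta$ be the Thom spectrum of the negative of the universal complex on $\sL^\beta$.

\begin{thm}[Theorem \ref{thm:main}]\label{thm0:main}
For every qcqs derived scheme $S$, there is a symmetric monoidal equivalence
\[
	\MS_S^\beta\simeq\Mod_{M\beta}(\MS_S).
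\]
\end{thm}

Restricting to $\A^1$-invariant objects recovers the two equivalences we started with, and also the equivalence $\SH^\fet(S)\simeq\SH(S)$, for which see \cite{Bac}.
The proof uses neither the theory of framed motives nor a reduction to fields.
Without $\A^1$-invariance, the closest earlier work is that of Zhang \cite{Zha}.
Theorem C of that paper describes $\MS_S$ by \textit{twisted} framed correspondences, whose left legs are finite quasi-smooth morphisms of arbitrary virtual dimension, so that Gysin maps are part of the structure.
Zhang also constructs framed transfers on motivic spectra and finite syntomic transfers on $\MGL$-modules \cite[\S21]{Zha}.
Our theorems classify all such transfers, and Theorem \ref{thm0:fr} shows that the ordinary and the twisted framed theories differ.

To prove Theorem \ref{thm0:main}, we identify the free object with transfers on a Thom space with a moduli stack of germs of quasi-finite morphisms, and we deform each germ to its linear part.
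The linear part need not be quasi-finite.
We therefore prove a moving lemma which removes the condition of quasi-finiteness (Lemma \ref{lem:moving}).
It takes the place of the cone theorem of \cite{GNP} and extends the infinite excision of \cite{AHIa}.
The deformation is controlled by a twisted form of Tang's Gysin map \cite{Tan}.

Section \ref{transfers} contains the definitions and a formal reduction.
Section \ref{homotopies} provides substitutes for $\A^1$-homotopies.
We study the moduli stack of germs in Section \ref{germs} and linearize it in Section \ref{linear}.
In Section \ref{thom}, we identify the resulting Thom spectra and prove the theorems.

\subsubsection*{Convention}

Schemes are derived and qcqs, rings are animated, and sheaves are Nisnevich sheaves.
Unless another site is named, a presheaf is defined on affine $S$-schemes.
It is \textit{finitary} if it preserves filtered colimits of rings.
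An \textit{iterated colimit} of given objects is an object of their closure under colimits.
We write $K$ for the $K$-theory space, $\V(\cE)=\Spec(\mathrm{Sym}\,\cE)$, and $\PP(\cE)=\mathrm{Proj}(\mathrm{Sym}\,\cE)$.
The derived zero locus of $s\colon\cE\to\cO$ is $V(s)$.
For quasi-smooth morphisms and their blowups, see \cite{KR}.

\section{Motivic spectra with transfers}\label{transfers}

Fix a scheme $S$.
For a pointed presheaf $A$, let $[A]\in\MS_S$ be the $\PP^1$-suspension spectrum of its restriction to smooth $S$-schemes.
The functor $[-]$ preserves colimits and smash products and inverts Nisnevich local equivalences.
We use the following facts.
\begin{enumerate}[label=(M\arabic*),leftmargin=*]
\item\label{M1} The $\infty$-category $\MS_S$ is stable and compactly generated, and blowup squares of closed immersions in $\Sm_S$ become cocartesian in it \cite[Proposition 2.2]{AHIa}.
\item\label{M2} The points $0,1,\infty$ define homotopic maps $\one\to[\PP^1_+]$ \cite[Theorem 4.1]{AHIa}.
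\item\label{M3} The Thom space $\Th_X(\cE)=\PP(\cE\oplus\cO)/\PP(\cE)$ is symmetric monoidal in $\cE$ as an object of $\MS_X$.
It extends to a map $K(X)\to\mathrm{Pic}(\MS_X)$, and hence to a symmetric monoidal colimit-preserving Thom spectrum functor on presheaves over $K$ \cite[\S\S3, 7]{AHIa}.
The Thom spectrum of the rank zero part of $K$ is $\MGL$.
\end{enumerate}
The monoidal structure in \ref{M3} is built from blowups with centers at infinity.
The collapse map $\Th_X(\cE)\to\V(\cE)/(\V(\cE)-0)$ is therefore symmetric monoidal.

\begin{definition}
Let $\sL(X)$ be the space of perfect complexes on $X$ of rank $0$ and Tor-amplitude in $[0,1]$.
Define $\Einf$-monoids over $\sL$ by
\[
	\sL^\fet=\{0\},\qquad \sL^\fsyn=\sL,\qquad \sL^\fr=\fib(\sL\to K).
\]
For $\beta\in\{\fet,\fsyn,\fr\}$, let $M\beta$ be the Thom spectrum of the map $\sL^\beta\to K$, $\ell\mapsto-\ell$.
It is an $\Einf$-algebra in $\MS_S$.
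A \textit{$\beta$-structure} on a quasi-smooth morphism $Z\to X$ of virtual dimension $0$ is a lift of $L_{Z/X}$ to $\sL^\beta(Z)$.
\end{definition}

A finite quasi-smooth morphism of virtual dimension $0$ is the same as a finite syntomic morphism \cite[Lemma 2.2.1]{EHKSYb}.
Let $\Corr^\beta(\Sm_S)$ be the semiadditive symmetric monoidal $\infty$-category of smooth $S$-schemes and spans $X\leftarrow Z\to Y$ whose left leg is finite and has a $\beta$-structure.
For $\beta=\fr$ it is constructed in \cite[\S4]{EHKSYa} and \cite[Appendix B]{EHKSYb}.

\begin{definition}\label{def:ms}
A \textit{sheaf with $\beta$-transfers} is a presheaf on $\Corr^\beta(\Sm_S)$ whose restriction to $\Sm_S$ is a sheaf.
We obtain $\MS^\beta_S$ from sheaves of spectra with $\beta$-transfers by imposing smooth blowup excision and inverting the pointed projective line.
\end{definition}

There is a symmetric monoidal functor $\gamma^*\colon\MS_S\to\MS^\beta_S$.
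Its right adjoint $\gamma_*$ forgets the transfers and is conservative.

\begin{theorem}\label{thm:main}
There is an equivalence of $\Einf$-algebras $\gamma_*\one\simeq M\beta$, and $\gamma_*$ induces a symmetric monoidal equivalence $\MS_S^\beta\simeq\Mod_{M\beta}(\MS_S)$.
\end{theorem}

The proof ends in Section \ref{thom}.
Here we reduce the theorem to a computation in $\MS_S$.

\subsubsection*{Lax spectra}

A \textit{lax spectrum} is a symmetric $\PP^1$-spectrum $A=(A_n)$ with no condition on its structure maps $\sigma\colon A_n\wedge\PP^1\to A_{n+1}$ \cite[\S1]{AIb}.
The $\infty$-categories $\MS_S$ and $\MS^\beta_S$ are symmetric monoidal localizations of lax spectra in sheaves of spectra, without and with transfers.
We denote the localizations by $L_\mot$ and $L^\beta_\mot$.
We also apply $L_\mot$ to lax spectra in pointed sheaves or in $\MS_S$.
The \textit{telescope} of $A$ is
\[
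	\Theta(A)=\colim_n\Sigma_{\PP^1}^{-n}[A_n]\in\MS_S.
\]
The next lemma is the familiar fact that $\pi_*$-isomorphisms are stable equivalences \cite{HSS}.

\begin{lemma}\label{lem:tel}
Every $\Theta$-equivalence of lax spectra is an $L_\mot$-equivalence.
\end{lemma}
\begin{proof}
A lax spectrum $A$ in $\MS_S$ amounts to a functor $F(I)=\Sigma^{-I}_{\PP^1}A_I$ on finite sets and injections, and $L_\mot A=\colim F$.
Passing to a cofiber, assume that $\Theta(A)=0$.
Then $F'=\colim_kF(-\sqcup\{1,\dotsc,k\})$ is zero.
The map $F\to F'$ is natural in $F$ and is an equivalence for constant functors.
Hence every map from $F$ to a constant functor is null, and $\colim F=0$.
\end{proof}

\begin{notation}
Let $\Vect_n^\fr$ be the stack of rank $n$ vector bundles $\cF$ with an equivalence $\cF\simeq\cO^n$ in $K$-theory.
Let $V_n$ be the stack of pairs $(\cF,s)$ with $\cF\in\Vect^\fr_n$ and $s\colon\cF\to\cO$, and let $V_n^\circ$ be the open substack where $s$ is surjective.
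Direct sums make the pointed sheaves $P_n=V_n/V_n^\circ$ into an $\Einf$-algebra $P$ in lax spectra, with structure maps induced by $\PP^1\to\A^1/\Gm\to P_1$.
\end{notation}

For a pointed sheaf $A$ on $\Sm_S$, let $h^\beta(A)$ be the pointed sheaf underlying the free sheaf with $\beta$-transfers on $A$.
Forgetting transfers commutes with sheafification, because a finite scheme over a henselian local scheme is a sum of henselian local schemes, cf.\ \cite[\S3.2]{EHKSYa}.
Thus $h^\beta$ preserves sifted colimits, and it preserves all colimits as a functor to sheaves of $\Einf$-monoids.
It is lax symmetric monoidal, so that $R^\beta=L_\mot h^\beta(P)$ is an $\Einf$-algebra in $\MS_S$.

\begin{lemma}\label{lem:formal}
Assume that:
\begin{enumerate}[label=\upshape{(\roman*)},leftmargin=*]
\item The unit $\one\to L_\mot P$ is an equivalence.
\item The map $R^\beta\otimes[A]\to L_\mot h^\beta(P\wedge A)$ is an equivalence for every pointed sheaf $A$ on $\Sm_S$.
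\end{enumerate}
Then $\gamma_*\one\simeq R^\beta$ as $\Einf$-algebras, and $\gamma_*$ induces a symmetric monoidal equivalence $\MS^\beta_S\simeq\Mod_{R^\beta}(\MS_S)$.
\end{lemma}
\begin{proof}
We write $\gamma^*$ and $\gamma_*$ also for the adjunction on sheaves of spectra and for its levelwise extension to lax spectra.
There $\gamma_*$ preserves colimits, since sheaves of spectra are closed under colimits of presheaves.
For a lax spectrum $F$ with transfers, set
\[
	\Psi(F)=L_\mot\gamma_*(\gamma^*P\otimes F).
\]
This functor is lax symmetric monoidal and preserves colimits.
Since $h^\beta(S^k\wedge A)$ is the $k$-fold bar construction of $h^\beta(A)$, we have
\[
	\gamma_*\gamma^*\Sigma^\infty A\simeq\colim_k\Sigma^{-k}\Sigma^\infty h^\beta(S^k\wedge A).
\]
By (ii), the algebra map $R^\beta\to\Psi(\one)$ is therefore an equivalence, and so is
\begin{equation}\label{eq:proj}
	R^\beta\otimes L_\mot E\to\Psi(\gamma^*E)
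\end{equation}
when $E$ is freely generated by $\Sigma^\infty A$ in level $0$.
The free object in level $k$ is obtained from it by shifting and inducing along $\Sigma_{n-k}\subset\Sigma_n$, which commutes with $\gamma_*$.
So \eqref{eq:proj} is an equivalence for these objects, and then for every lax spectrum $E$.
The kernel of $L^\beta_\mot$ is generated under colimits by the image under $\gamma^*$ of the kernel of $L_\mot$.
Hence $\Psi$ annihilates it.

The cofiber $C$ of $\gamma^*P\otimes F\to L^\beta_\mot(\gamma^*P\otimes F)$ lies in that kernel.
It is also a $\gamma^*P$-module, hence a retract of $\gamma^*P\otimes C$.
So $L_\mot\gamma_*C$ is a retract of $\Psi(C)=0$.
With (i), we get lax symmetric monoidal equivalences
\[
	\Psi(F)\simeq\gamma_*L^\beta_\mot(\gamma^*P\otimes F)\simeq\gamma_*L^\beta_\mot F.
\]
Thus the conservative functor $\gamma_*\colon\MS_S^\beta\to\MS_S$ preserves colimits, and $\gamma_*\gamma^*\simeq R^\beta\otimes(-)$ by \eqref{eq:proj}.
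The Barr--Beck--Lurie theorem finishes the proof.
\end{proof}

\section{Projective homotopies and a moving lemma}\label{homotopies}

In Sections \ref{homotopies}--\ref{linear} we assume that $S$ is affine.
We write $\lambda$ for the coordinate of $\A^1\subset\PP^1$.

\begin{lemma}\label{lem:null}
Let $U\subset X$ and $U'\subset X'$ be subpresheaves, and let $H\colon X\times\A^1\to X'$ send $U\times\A^1$ and $X\times\Gm$ into $U'$.
Then the restriction of $H$ to $\lambda=0$ induces the zero map $[X/U]\to[X'/U']$.
\end{lemma}
\begin{proof}
The map $H$ induces $(X/U)\wedge(\A^1/\Gm)\to X'/U'$.
The point $0$ of $\A^1/\Gm\simeq\PP^1/(\PP^1-0)$ factors through $(\PP^1,\infty)$, where it is null by \ref{M2}.
\end{proof}

\begin{definition}
A \textit{Milnor square} is a cartesian square of rings $R=R_1\times_{R_0}R_2$ with $R_2\to R_0$ surjective on $\pi_0$.
A \textit{Milnor presheaf} is a finitary presheaf which carries the zero ring to a point and Milnor squares to cartesian squares.
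\end{definition}

\begin{lemma}[Moving lemma]\label{lem:moving}
Let $\sT$ be a Milnor presheaf and $\sU\subset\sT$ an open subpresheaf.
Suppose that every map $X\to\sT$ with $X$ affine extends to an affine \'etale neighborhood $X^+$ of $X\times0$ in $X\times\A^1$, in such a way that $X^+_{\lambda\ne0}$ maps into $\sU$.
Then $[\sT/\sU]=0$.
\end{lemma}
\begin{proof}
For an affine scheme $X$ over $\sT$, let $U\subset X$ be the preimage of $\sU$, and put $c(X)=[X/U]$.
The map $c(X)\to c(X^+)$ is null.
Indeed, the preimage $U^+$ of $U$ under $X^+\to X$ maps into $\sU$, as one sees separately on the points with $\lambda=0$ and $\lambda\ne0$.
So the map factors through
\[
	X^+/(X^+_{\lambda\neq0}\cup U^+)\simeq(X/U)\wedge(\A^1/\Gm),
\]
where we used Nisnevich excision, and Lemma \ref{lem:null} applies.

The object $[\sT/\sU]$ is the colimit of $c(X)$ over the smooth affine $S$-schemes $X$ over $\sT$.
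The indexing $\infty$-category receives a cofinal map from a poset \cite[\S4.2.3]{HTT}, which is the filtered union of its finite subposets.
By compact generation, it suffices to show that $\colim_Ic(X_i)\to[\sT/\sU]$ is null for every diagram $X$ of affine schemes over $\sT$ indexed by a finite poset $I$.

Given $j\in I$, define a new diagram by
\[
	X'_i=\begin{cases}X_i\sqcup_{X_j}X_j^+&\text{if }i\ge j,\\ X_i&\text{otherwise,}\end{cases}
\]
with pushouts taken in affine schemes.
These pushouts are Milnor squares, so they are also pushouts in affine schemes over $\sT$.
We obtain a map $X\to X'$ of diagrams over $\sT$ such that $c(X_j)\to c(X'_j)$ is null.
Doing this for each $j$ in turn gives a map $X\to X^{(1)}$ which $c$ sends to an objectwise null map.
We repeat the construction to get $X\to X^{(1)}\to\dotsb\to X^{(r)}$, where $r=|I|$.

Every $I$-diagram in a stable $\infty$-category has a filtration with $r$ graded pieces, each left Kan extended from one element of $I$.
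A map out of such a piece becomes null after composition with an objectwise null map.
By induction on the filtration, $c(X)\to c(X^{(r)})$ is null as a map of diagrams.
The map $\colim_Ic(X_i)\to[\sT/\sU]$ factors through its colimit.
\end{proof}

\subsubsection*{Twisted homotopies}

On $\PP^1$ we take $\cO(1)=\cO([0])$, trivialized by $\lambda^{-1}$ at the points $0$ and $1$.
We also write $\lambda$ for its canonical section, which vanishes at $0$.

Let $B$ be a presheaf and $\cG$ a vector bundle of positive rank on $B\times\PP^1$.
Let $D$ be the blowup of $\Pi=\PP(\cG\oplus\cO)$ along the zero section over $\lambda=0$.
It is also the blowup of $\Pi'=\PP(\cG(1)\oplus\cO)$ along the hyperplane at infinity over $\lambda=0$.
Let $E$ and $E'$ be the respective exceptional divisors.
Then $E'$ is the strict transform of the fiber $\Pi_0$, and $E\simeq\Pi'_0$.
The two hyperplanes at infinity have the same strict transform $H\simeq\PP(\cG)$.

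\begin{lemma}\label{lem:elem}
The following hold in $\MS_S$.
\begin{enumerate}[label=\upshape{(\roman*)},leftmargin=*]
\item The map $D/(E'\sqcup_{H_0}H)\to\Th_{B\times\PP^1}(\cG(1))$ is an equivalence, and it remains so after any smooth base change over $\PP^1$.
\item Let $\cE$ be a vector bundle of positive rank on $B$ and $k\in\Z$.
Then the inclusion of the fiber at $1$
\[
	\Th_B(\cE)\to\Th_{B\times\PP^1}(\cE(k))/\Th_{B\times0}(\cE(k))
\]
is null.
\end{enumerate}
\end{lemma}
\begin{proof}
The equivalences below follow from \ref{M1} when $B$ is smooth, and in general by taking colimits.
Part (i) follows from $D/E'\simeq\Pi'/H_0$.
For (ii), the quotient $D/(E\sqcup_{E\cap E'}E')$ is the cofiber of $E'/(E\cap E')\to D/E$.
By excision this is the cofiber of $\Pi_0/B\to\Pi/B$, which is $\Pi/\Pi_0$.
In the same way it is $\Pi'/\Pi'_0$.
Dividing by $H/H_0$, we see that the map in (ii) is independent of $k$ up to equivalence.
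For $k=0$ it is null by \ref{M2}.
\end{proof}

\begin{notation}\label{not:twist}
For each $n\ge1$, choose an equivalence $\cO(1)^n+\cO(-n)\simeq\cO^{n+1}$ in $K(\PP^1_\Z)$.
As $K_1(\Z)=\{\pm1\}$, we can trivialize the fibers of $\cO(-n)$ at $0$ and $1$ so that it restricts to the tautological equivalence at both points.
For $\cF\in\Vect^\fr_n(X)$, the bundle $\cF(1)\oplus\cO(-n)$ is then a point of $\Vect^\fr_{n+1}(X\times\PP^1)$ with fibers $\cF\oplus\cO$ at $0$ and $1$.
We do the same for $\cF(-1)\oplus\cO(n)$.
\end{notation}

\section{Moduli stack of germs}\label{germs}

Algebraic $K$-theory is not a Milnor presheaf, so we first resolve the stacks that involve it.

For a Milnor square, base change identifies connective $R$-modules with compatible pairs of connective modules over $R_1$ and $R_2$ \cite[Theorem 16.2.0.2]{SAG}.
The same then holds for algebras.
An object is compact if its two components are, and the Tor-amplitude and rank of a perfect complex can be checked at points.
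Hence perfect complexes of Tor-amplitude in $[0,1]$, vector bundles, and quasi-smooth or \'etale algebras glue along Milnor squares.
In particular, $\sL$ and the stack $\A^n/\GL_n$ of rank $n$ bundles with a map to $\cO$ are Milnor presheaves.

\begin{definition}
A map $M\to M'$ of Milnor presheaves is \textit{admissible} if, for every henselian surjection $R\to R'$, the map $M(R)\to M(R')\times_{M'(R')}M'(R)$ is surjective on $\pi_0$.
\end{definition}

Admissible maps are stable under composition and base change.
They include smooth morphisms of affine schemes and $\A^n/\GL_n\to S$.
We use Mathew's criterion \cite[Proposition A.0.1]{EHKSYb}: \textit{if $T$ is affine and $M\to T$ is admissible, then $M$ is left Kan extended from smooth affine $T$-schemes}, that is, it is a colimit of such schemes.

Let $\sL'\subset\sL$ be the subpresheaf of complexes whose class in $K_0$ vanishes.

\begin{lemma}\label{lem:res}
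Each of the presheaves $\{0\}$, $\sL'$, and $\sL^\fr$ is an iterated colimit, over $\sL'$, of Milnor presheaves admissible over $\sL$.
The presheaf $V_n$ is an iterated colimit of Milnor presheaves admissible over $\A^n/\GL_n$.
\end{lemma}
\begin{proof}
The map $\cofib\colon\Mat_m\to\sL$ from the scheme of $m\times m$ matrices is admissible.
Indeed, a surjection $\cO^m\to\ell$ and a basis of its fiber both lift along a henselian surjection, by Nakayama's lemma.
The case $m=0$ settles $\{0\}$.
The image of $\coprod_m\Mat_m\to\sL$ is $\sL'$.
So $\sL'$ is the colimit of the \v{C}ech nerve, whose terms are coproducts of the admissible presheaves $C=\Mat_{m_0}\times_\sL\dotsb\times_\sL\Mat_{m_j}$.

We have $C\times_\sL\sL^\fr\simeq C\times\Omega K$.
To treat $\sL^\fr$, it therefore suffices to show that $\Omega K$ is left Kan extended from smooth affine schemes.
This Kan extension preserves colimits and finite products, so it commutes with bar constructions and group completion.
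The group completion of $\coprod_nB\GL_n$ is $\Z\times B\Omega K$, so $B\Omega K$ is left Kan extended.
The Kan extension of the restriction of $\Omega K$ is then a group with bar construction $B\Omega K$, and hence is $\Omega K$.

Finally, $V_n$ is the pullback of $\sL^\fr$ along $\A^n/\GL_n\to\sL$, $(\cF,s)\mapsto\cF\oplus\cO^n[1]$.
\end{proof}

\begin{definition}\label{def:germ}
Let $Y$ be a smooth affine $S$-scheme.
A \textit{germ of level $n$} over an affine scheme $X$ consists of:
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item an affine quasi-smooth morphism $Z\to X$ of virtual dimension $0$ with a $\beta$-structure;
\item a map $Z\to Y$;
\item a point $(\cF,s)\in V_n(Z)$ whose zero locus $W=V(s)$ is finite over $X$.
\end{enumerate}
We call $W$ the \textit{support}.
A morphism of germs is an \'etale $X$-morphism $Z'\to Z$ which is an isomorphism over $W$, with an identification of the data on $Z'$ with the pullback of the data on $Z$.
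Let $\Germ_n(Y)(X)$ be the $\infty$-category of germs, and let $G_n(Y)$ be the sheafification of its classifying space $X\mapsto\lvert\Germ_n(Y)(X)\rvert$.
\end{definition}

The germs with empty support form a component with the initial object $Z=\varnothing$.
They define a base point of $G_n(Y)$, which is an open subsheaf.
Fiber products over $X$ and direct sums of bundles make $G(S)$ an $\Einf$-algebra in lax spectra, with $G(Y)$ a module over it.
The structure maps come from the map $P\to G(S)$ given by $Z=X$.
We consider two open conditions, both stable under products.
The superscript $\qf$ means that $Z\to X$ is quasi-finite at every point of $W$, and the superscript $\cl$ means that $W\to X$ is a closed immersion.

\begin{remark}\label{rem:stalk}
The presheaves compared in this remark and in the next lemma are finitary, and they are defined over a base of finite presentation over $\Z$ to which $Y$ descends.
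Over such a base, Nisnevich $\infty$-topoi have finite homotopy dimension.
So local equivalences between these presheaves can be tested on henselian local schemes $X$.

For example, $G_n(Y)$ does not change if we only allow germs with $L_{Z/X}\in\sL'(Z)$.
Indeed, over such an $X$ the support is semilocal.
The \'etale neighborhoods of the support which satisfy the condition thus form a nonempty cofiltered $\infty$-category, and Quillen's Theorem A applies.
\end{remark}

\begin{lemma}\label{lem:free}
There is an equivalence $h^\beta(P_n\wedge Y_+)\simeq G_n^\qf(Y)$, natural in $Y$ and compatible with products.
For $\beta=\fet$, the map $P_n\to G^\cl_n(S)$ is an equivalence.
\end{lemma}
\begin{proof}
For a presheaf $A$, let $H(A)(X)$ be the space of finite morphisms $Z\to X$ with a $\beta$-structure and a point of $A(Z)$.
By Lemma \ref{lem:res} and Mathew's criterion, $V_n$ is left Kan extended from smooth affine schemes.
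Since it preserves finite products, it is a sifted colimit of such schemes, and $V_n^\circ$ is the colimit of the corresponding open subschemes.
Hence $h^\beta(P_n\wedge Y_+)$ is the sheafified cofiber of
\[
	H(V_n^\circ\times Y)\to H(V_n\times Y)
\]
in $\Einf$-monoids.
A point of $H(V_n\times Y)$ is a germ, and this defines a map to $G_n^\qf(Y)$ which respects disjoint unions and products.
It sends $H(V_n^\circ\times Y)$ into the base point, so it induces a map from the cofiber.

Let $X$ be henselian local.
Then $H(V_n\times Y)(X)$ is the product of $H(V_n^\circ\times Y)(X)$ and the monoid $H'$ of those $Z$ all of whose components meet $W$.
So the cofiber is $H'$.
For a germ $Z$ in $\Germ^\qf_n(Y)(X)$, the sum $Z_f$ of the local schemes of $Z$ at the closed points of $W$ is open and closed in $Z$ and finite over $X$.
A morphism of germs induces an isomorphism on these parts, which are henselian.
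The functor $Z\mapsto Z_f$ and the natural map $Z_f\to Z$ give $\lvert\Germ_n^\qf(Y)(X)\rvert\simeq H'$.

If $Z\to X$ is \'etale and $W\to X$ is a closed immersion, then $Z_f$ is empty or equal to $X$.
This proves the last assertion.
\end{proof}

The next lemma embeds the support by the graph of a function.
This device goes back to Voevodsky's framed correspondences; see also \cite[\S24]{Zha}.

\begin{lemma}\label{lem:closed}
The maps $G^\cl(Y)\to G(Y)$ and $G^{\cl,\qf}(Y)\to G^\qf(Y)$ are $\Theta$-equivalences.
\end{lemma}
\begin{proof}
We treat the first map; the constructions preserve the condition $\qf$.
Fix $n$, and let $J_m=G_n(Y\times\A^m)$ be the sheaf of germs with a map $g\colon Z\to\A^m$.
Let $J_m^\circ$ be the open subsheaf where $g$ induces a closed immersion $W\to\A^m_X$.
Appending the zero function gives maps $J_m/J_m^\circ\to J_{m+1}/J^\circ_{m+1}$.

We claim that $\colim_m[J_m/J_m^\circ]=0$.
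Write $\lvert\Germ_n(Y)\rvert$ as the colimit of its nerve.
A $k$-simplex is a germ $Z$ with a chain of $k$ affine \'etale neighborhoods of its support.
Since colimits are universal, it suffices to prove the claim after pulling back to an affine scheme $X$ equipped with such a simplex.
Then $J_m$ becomes the presheaf $X'\mapsto\cO(Z_{X'})^m$ over $X$.
Choose $a_1,\dotsc,a_r\in\pi_0\cO(Z)$ which generate $\pi_0\cO(W)$ over $\pi_0\cO(X)$.
Lemma \ref{lem:null} applies to $(g,\lambda)\mapsto(g,\lambda a_1,\dotsc,\lambda a_r)$.
It shows that the transition map from stage $m$ to stage $m+r$ is null, which proves the claim.

Given a germ over $X$ with a map $g$, we get a germ of level $n+m$ over $\A^m_X$, namely $\A^m_Z$ with the bundle $\cF\oplus\cO^m$ and the map $(s,x-g)$ to $\cO$.
Here $x$ is the coordinate of $\A^m$.
Its support is $W$, mapped to $\A^m_X$ by $g$.
Since $W$ is finite over $X$, its image is closed in $X\times(\PP^1)^m$.
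Extending by the base point outside this image, we obtain
\[
	(J_m/J_m^\circ)\wedge(\PP^1)^{\wedge m}\to G_{n+m}(Y)/G^\cl_{n+m}(Y).
\]
For $g=0$ this is the iterated structure map on $J_0/J_0^\circ=G_n(Y)/G_n^\cl(Y)$.
By the claim, every map from a compact object to a stage of $\Theta(G(Y)/G^\cl(Y))$ dies at a later stage.
So this telescope vanishes.
\end{proof}

\subsubsection*{Germs with fixed support}

Let $Q_n$ be the stack of quasi-smooth closed immersions of virtual codimension $n$.
Taking supports gives a map $G^\cl_n(Y)\to Q_n$.
Fix $k\ge0$, a smooth affine $S$-scheme $T$, and a point $W_T\to T$ of $Q_n(T)$.
For a presheaf $M$ over $\sL'\times\A^n/\GL_n$ and an affine $T$-scheme $X$, let $\sT(M)(X)$ be the space of the following data:
\begin{itemize}[leftmargin=*]
\item an affine quasi-smooth morphism $Z\to X$ of virtual dimension $0$;
\item a point $(\cF,s)\in(\A^n/\GL_n)(Z)$ with an equivalence $V(s)\simeq W_T\times_TX$ over $X$;
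\item a lift of $(L_{Z/X},\cF,s)$ to $M(Z)$;
\item a chain $Z_k\to\dotsb\to Z_0=Z$ of affine \'etale neighborhoods of $V(s)$.
\end{itemize}
The functor $M\mapsto\sT(M)$ preserves colimits of presheaves.

\begin{lemma}\label{lem:key}
Suppose that $M$ is a Milnor presheaf which is admissible over $\sL\times\A^n/\GL_n$.
\begin{enumerate}[label=\upshape{(\Alph*)},leftmargin=*]
\item $\sT(M)$ is a Milnor presheaf which is admissible over $T$.
\item $[\sT(M)/\sT(M)^\qf]=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(A) All the data are finitary.
They glue along Milnor squares, because the base change of a Milnor square to $Z$ is again a Milnor square.
It remains to lift a point $(Z',\cF',s',\dotsc)$ along a henselian surjection $R\to R'$.
Let $W$ and $W'$ be the pullbacks of $W_T$ to $R$ and $R'$.

Embed $Z'$ into $\A^m_{R'}=\Spec R'[t]$.
Since $L_{Z'/R'}$ is zero in $K_0$, the conormal bundle is free after enlarging $m$.
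Lift a basis to elements $f'_1,\dotsc,f'_m$ of $\pi_0\fib(R'[t]\to\cO(Z'))$.
The closed immersion $Z'\to V(f')$ has trivial cotangent complex, so it is open.
After a translation, we may assume that $t=0$ on $W'$.
Let $I$ be the fiber of the map $R[t]\to\cO(W)$ with $t\mapsto0$.
Then the $f_i'$ define elements of $\pi_0(I\otimes_RR')$.
Choose arbitrary lifts $f_i\in\pi_0I$.
They give a closed immersion $W\to V(f)$ which lifts $W'\to V(f')$.

Let $Z^h$ be the henselization of $V(f)$ along $Z'$.
The pair $(W,W')$ is henselian, so $Z^h$ is also the henselization along $Z'\cup W$.
Lift $\cF'$ to a vector bundle $\cF$ on $Z^h$.
By projectivity, the map $s'\colon\cF'\to\fib(\cO_{Z'}\to\cO_{W'})$ lifts to $s\colon\cF\to\fib(\cO_{Z^h}\to\cO_W)$.
The induced map $\cO_{V(s)}\to\cO_W$ of almost perfect modules on $Z^h$ is an equivalence over $Z'$, hence an equivalence by Nakayama's lemma.
The given point of $M(Z')$ lifts compatibly to $M(Z^h)$ by admissibility.
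All these data descend to an affine \'etale neighborhood $Z$ of $Z'\cup W$ in $V(f)$ with $Z_{R'}=Z'$.

Lastly, lift the chain one step at a time to affine \'etale maps $Z_j\to Z_{j-1}$.
The preimage of $W$ in $Z_j$ is the sum of $W$ and a closed subscheme disjoint from $Z'_j$.
We remove the latter by inverting a function which is a unit on $Z_j'\cup W$.

(B) We verify the hypothesis of Lemma \ref{lem:moving}.
Given a point over $R'$, let $R$ be the henselization of $R'[\lambda]$ along $\lambda=0$.
In the construction above, choose
\[
	f_i=f_i'+\lambda t_i^d,
\]
where $d$ exceeds the total degrees of all the $f'_i$ in $\pi_0R'[t]$.
Then $V(f)$ is finite over the locus $\lambda\ne0$, so the \'etale $V(f)$-scheme $Z$ is quasi-finite there.
The lift and the \'etale map $Z\to V(f)$ descend to an affine \'etale neighborhood of $\lambda=0$ in $\A^1_{R'}$, as required.
\end{proof}

We call a map $X\to Q_n$ \textit{transverse} if $X$ and the corresponding closed subscheme are smooth $S$-schemes.

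\begin{corollary}\label{cor:key}
The following hold.
\begin{enumerate}[label=\upshape{(\roman*)},leftmargin=*]
\item The map $G^\qf(Y)\to G(Y)$ is a $\Theta$-equivalence.
\item As a sheaf over $Q_n$, $G_n^\cl(Y)$ is an iterated colimit of transverse maps.
\end{enumerate}
\end{corollary}
\begin{proof}
By Remark \ref{rem:stalk}, $G^\cl_n(Y)$ is the colimit of a simplicial presheaf whose $k$-th term has pullback $\sT(M)$ along $T\to Q_n$, where $M=(\sL^\beta\times_\sL\sL')\times V_n\times Y$.
By Lemma \ref{lem:res}, this $M$ is an iterated colimit of presheaves to which Lemma \ref{lem:key} applies.
Part (B) of that lemma gives $[G_n^\cl(Y)/G_n^{\cl,\qf}(Y)]=0$.
Now (i) follows from Lemma \ref{lem:closed}.

By part (A) and Mathew's criterion, $\sT(M)$ is a colimit of smooth $T$-schemes.
So for (ii) it suffices to show that $Q_n$ is an iterated colimit of transverse maps.
The origin defines an effective epimorphism $\A^n\to Q_n$.
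Its pullback to an affine scheme $T$ is an open subpresheaf of $X\mapsto\Omega^\infty(I^n\otimes\cO(X))$, where $I=\fib(\cO(T)\to\cO(W_T))$.
The connective module $I$ is a sifted colimit of finite free modules, so this pullback is a colimit of smooth $T$-schemes.
Hence each term of the \v{C}ech nerve of $\A^n\to Q_n$ is an iterated colimit of smooth $\A^n$-schemes, and these are transverse.
\end{proof}

\section{Linearization of germs}\label{linear}

\begin{definition}
Let $B_n$ be the stack classifying $\ell\in\sL^\beta$, $\cF\in\Vect^\fr_n$, and a map $\cF\to\ell$ which is surjective on $\pi_0$.
The fiber of this map is a rank $n$ vector bundle $\cE$.
We write $\varphi\colon\cE\to\cF$ for the canonical map.
\end{definition}

The linear map $\V(\cF)\to\V(\cE)$ has the pullback of $\ell$ as its cotangent complex.
With the tautological map $\cF\to\cO$ on $\V(\cF)$, it is a germ over $\V(\cE)$ supported on the zero section.
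We obtain maps
\[
	t_n\colon\Th_{B_n\times Y}(\cE)\to\V(\cE)/(\V(\cE)-0)\to G_n^\cl(Y).
\]
They carry direct sums to products of germs.
By \ref{M3}, they form a map $t$ of lax spectra in $\MS_S$, which for $Y=S$ is a map of $\Einf$-algebras.
The structure maps of the source are given by $\varphi\mapsto\varphi\oplus\id_\cO$.

\begin{lemma}\label{lem:lin}
The map $t$ is a $\Theta$-equivalence.
\end{lemma}
\begin{proof}
Fix $n\ge1$, and abbreviate $T_n=[\Th_{B_n\times Y}(\cE)]$ and $\Sigma=\Sigma_{\PP^1}$.
We construct a map $\rho\colon\Sigma[G_n^\cl(Y)]\to\Sigma T_n$ such that
\begin{equation}\label{eq:rho}
	\rho\circ\Sigma t_n\text{ is an equivalence},\qquad \sigma\simeq\sigma\circ\Sigma t_n\circ\rho.
\end{equation}
The first property shows that $\Theta(t)$ is injective on homotopy classes of maps from compact objects.
The second shows that it is surjective.

\textit{Step 1: the Gysin map.}
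We follow Tang's construction \cite{Tan}, twisted by the line bundle $\cM=\cO(-n)$ on $\PP^1$.
Let $X$ be a sheaf over $Q_n$, with closed immersion $W\to X$ and conormal bundle $\cN$.
Let $D$ be the blowup of $X\times\PP^1$ along $W\times0$.
Its fiber at $0$ consists of $\PP(\cN\oplus\cO)$ and $\mathrm{Bl}_WX$, which meet along $\PP(\cN)$.
Put
\[
	\D(X)=[\Th_D(\cM)/\Th_{\mathrm{Bl}_WX}(\cM)],\qquad \Lambda=[\Th_{\PP^1}(\cM)/\Th_0(\cM)].
\]
The exceptional divisor and the blowdown give a null sequence
\begin{equation}\label{eq:cof}
	\Sigma[\Th_W(\cN)]\xrightarrow{i_0}\D(X)\to[X_+]\otimes\Lambda.
\end{equation}
All terms preserve colimits in $X$.
If $X$ is transverse, then \eqref{eq:cof} is a cofiber sequence, by \ref{M1} applied to the blowups $D$ and $\mathrm{Bl}_WX$.
So it is a cofiber sequence for every iterated colimit of transverse maps.

The fiber at $1$ gives a map $i_1\colon\Sigma[X_+]\to\D(X)$.
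Its composite to $[X_+]\otimes\Lambda$ is induced by a map $\Sigma\one\to\Lambda$ which is null by Lemma \ref{lem:elem} (ii).
Fix a nullhomotopy.
It determines a map
\[
	g\colon\Sigma[X_+]\to\Sigma[\Th_W(\cN)]\qquad\text{with}\qquad i_0\circ g\simeq i_1,
\]
naturally in $X$.
If $X'\to X$ is a map of such sheaves and the closed subscheme of $X'$ is empty, then $g$ descends to $\Sigma[X/X']$, and $i_0\circ g\simeq i_1$ holds in $\D(X)/\D(X')$.

\textit{Step 2: Thom spaces.}
Let $X=\PP_B(\cE\oplus\cO)$ with its zero section and $X'=\PP_B(\cE)$, for a rank $n$ bundle $\cE$ on a presheaf $B$.
On smooth schemes these are colimits of transverse maps.
We claim that the endomorphism $g$ of $\Sigma[\Th_B(\cE)]$ is an equivalence.
By naturality, we may assume that $B$ is smooth and $\cE$ is trivial.
Lemma \ref{lem:elem} (i) identifies $\D(X)/\D(X')$ with the Thom spectrum of $\cO(1)^n+\cM$ over $B\times\PP^1$, and $i_0,i_1$ with the inclusions of two fibers.
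This class is constant in $K$-theory.
By \ref{M3}, there is a map $r$ from that Thom spectrum to $\Sigma^{n+1}[B_+]$ such that $r\circ i_0$ and $r\circ i_1$ are equivalences.
Since $i_0\circ g\simeq i_1$, the claim follows.

Now take $X=G^\cl_n(Y)$ and let $X'$ be the base point.
Step 1 applies by Corollary \ref{cor:key} (ii).
For a germ with closed support, the transitivity sequence of $W\to Z\to X$ gives a cofiber sequence
\begin{equation}\label{eq:lin}
	\cN\to\cF|_W\to L_{Z/X}|_W.
\end{equation}
It defines a map $W\to B_n\times Y$ under which $\cE$ pulls back to $\cN$.
Let $c\colon\Sigma[\Th_W(\cN)]\to\Sigma T_n$ be the induced map, and set $\rho=c\circ g$.
For a linear germ, \eqref{eq:lin} returns the given point of $B_n$.
So $\rho\circ\Sigma t_n$ is the map $g$ for $B=B_n\times Y$, which is an equivalence.

\textit{Step 3: deformation of a germ.}
Let $Z\to X$ be a germ with closed support $W$ over an affine scheme.
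Let $D_WX=D-\mathrm{Bl}_WX$ be the deformation to the normal bundle, and define $D_WZ$ in the same way.
For a $\PP^1$-scheme $U$ with fiber $U_0$ at $0$, the points of this space are
\[
	(D_WZ)(U)=Z(U)\times_{Z(U_0)}W(U_0),
\]
and similarly for $X$; see \cite{HKR}.
The morphism $D_WZ\to D_WX$ is affine and of finite presentation.
By the formula, its relative derivations with values in a module $F$ on $U$ are the maps from $L_{Z/X}$ to $\fib(F\to F\otimes\cO_{U_0})=F(-1)$.
Hence
\[
	L_{D_WZ/D_WX}\simeq L_{Z/X}\otimes\cO(1).
\]
In all three cases, a $\beta$-structure can be tensored with a line bundle.
So $D_WZ\to D_WX$ inherits a $\beta$-structure.

The scheme $D_WZ$ classifies factorizations of $s$ through $\lambda\colon\cF\to\cF(1)$.
The universal map $\cF(1)\to\cO$ has zero locus $W\times\PP^1$.
We pull back to the total space of $\cM$ and add the tautological map $\cM\to\cO$.
By Notation \ref{not:twist}, the result is a germ of level $n+1$ over $\V_{D_WX}(\cM)$, with bundle $\cF(1)\oplus\cM$ and closed support $W\times\PP^1$.
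This support is closed in $\PP_D(\cM\oplus\cO)$.
It meets neither the section at infinity nor the preimage of $\mathrm{Bl}_WX$.
We extend by the base point outside the support.
The construction is functorial in $X$ and in morphisms of germs, so it defines
\[
	\delta\colon\D(G_n^\cl(Y))/\D(*)\to[G^\cl_{n+1}(Y)].
\]

At $\lambda=1$ we get $\delta\circ i_1\simeq\sigma$.
At $\lambda=0$, the morphism $D_WZ\to D_WX$ becomes the linear map $\V(\cF|_W)\to\V(\cN)$, and the formula for its cotangent complex becomes \eqref{eq:lin}.
The projection of this fiber to $Z$ factors through $W$, so the $\beta$-structure, the bundle, and the map to $Y$ are pulled back from $W$.
Thus $\delta\circ i_0\simeq\sigma\circ\Sigma t_n\circ c$.
Therefore
\[
	\sigma\simeq\delta\circ i_1\simeq\delta\circ i_0\circ g\simeq\sigma\circ\Sigma t_n\circ\rho,
\]
which completes the proof of \eqref{eq:rho}.
\end{proof}

\section{Thom spectra and their modules}\label{thom}

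The base $S$ is again arbitrary.
On $B_n$ we have $\cE-\cO^n\simeq\cE-\cF\simeq-\ell$ in $K$-theory, compatibly with direct sums.
The maps $B_n\to\sL^\beta$ thus induce a map of $\Einf$-algebras in lax spectra
\[
	q\colon([\Th_{B_n}(\cE)])_n\to(\Sigma^n_{\PP^1}M\beta)_n.
\]
We recall that, on affine schemes, the map from $\colim_n\Vect_n$ to the rank zero part of $K$ is acyclic \cite[Lemma 2.1.1]{EHKSYb}.
In particular,
\begin{equation}\label{eq:acyclic}
	\colim_n[(\Vect^\fr_n)_+]\simeq\one.
\end{equation}

\begin{lemma}\label{lem:thom}
The map $q$ is a $\Theta$-equivalence.
\end{lemma}
\begin{proof}
The telescope of the source is the Thom spectrum of $\colim_nB_n\to\sL^\beta\to K$.
Writing $\sL^\beta$ as a colimit of smooth affine schemes, we may replace $S$ by such a scheme and fix $\ell\in\sL^\beta(S)$.
Let $A_n$ be the stack of $\cF\in\Vect_n^\fr$ with a map $a\colon\cF\to\ell$, and let $A_n^\circ$ be the open substack where $a$ is surjective.
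The transition maps are $(\cF,a)\mapsto(\cF\oplus\cO,(a,0))$.
We must show that $\colim_n[A^\circ_{n+}]\simeq\one$.

Choose a surjection $b\colon\cO^r\to\ell$.
Lemma \ref{lem:null}, applied to $(\cF\oplus\cO^r,(a,\lambda b))$, gives $\colim_n[A_n/A_n^\circ]=0$.
Next, the pair $(\cF(-1)\oplus\cO(n),(\lambda a,0))$ defines a map $A_n\times\PP^1\to A_{n+1}$.
At $1$ it is the transition map, and at $0$ it factors through the zero section $\Vect^\fr_{n+1}\to A_{n+1}$.
The zero sections have retractions.
By \ref{M2}, they therefore induce an equivalence on colimits, and we conclude by \eqref{eq:acyclic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The constructions above give maps of $\Einf$-algebras in lax spectra
\[
	[h^\beta(P)]\to[G^\qf(S)]\to[G(S)]\leftarrow[G^\cl(S)]\xleftarrow{t}([\Th_{B_n}(\cE)])_n\xrightarrow{q}(\Sigma^n_{\PP^1}M\beta)_n
\]
over any base.
Whether they are $\Theta$-equivalences is a Zariski local question on $S$, and so are the hypotheses of Lemma \ref{lem:formal}.
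So we may assume that $S$ is affine.
Then the five maps are $\Theta$-equivalences by Lemma \ref{lem:free}, Corollary \ref{cor:key}, and Lemmas \ref{lem:closed}, \ref{lem:lin}, and \ref{lem:thom}, respectively.
By Lemma \ref{lem:tel}, $R^\beta\simeq M\beta$ as $\Einf$-algebras.

For $\beta=\fet$ we have $P\simeq G^\cl(S)$ and $M\beta=\one$.
This proves hypothesis (i) of Lemma \ref{lem:formal}.
Both sides of hypothesis (ii) preserve sifted colimits in $A$, so it suffices to treat $A=Y_+$ with $Y$ smooth and affine.
By Lemma \ref{lem:free} and Corollary \ref{cor:key}, we need that $G(S)\wedge Y_+\to G(Y)$ is a $\Theta$-equivalence.
Both sides receive compatible $\Theta$-equivalences from $([\Th_{B_n\times Y}(\cE)])_n$, by Lemmas \ref{lem:closed} and \ref{lem:lin}.
Lemma \ref{lem:formal} now gives the theorem.
\end{proof}

\begin{corollary}\label{cor:mgl}
There are symmetric monoidal equivalences $\MS^\fet_S\simeq\MS_S$ and $\MS^\fsyn_S\simeq\Mod_\MGL(\MS_S)$.
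\end{corollary}
\begin{proof}
The first is Theorem \ref{thm:main} for $\beta=\fet$.
For $\beta=\fsyn$, we must show that the $\Einf$-map $M\beta\to\MGL$ induced by $\ell\mapsto-\ell$ is an equivalence.
Here $B_n$ is the vector bundle of all maps $\varphi\colon\cE\to\cF$ over $\Vect_n\times\Vect_n^\fr$.
Let $z$ be the map on Thom spaces of $\cE$ induced by its zero section.
The family $\lambda\varphi\colon\cE(-1)\to\cF$ induces a map
\[
	\Th_{B_n\times\PP^1}(\cE(-1))\to\Th_{B_n}(\cE).
\]
It is the identity on the fiber at $1$, and it factors through $z$ on the fiber at $0$.
By Lemma \ref{lem:elem} (ii), the inclusion of the first fiber factors through the second in $\MS_S$.
So $z$ has a section as well as a retraction, and the projection
\[
	[\Th_{B_n}(\cE)]\to[\Th_{\Vect_n}(\cE)]\otimes[(\Vect_n^\fr)_+]
\]
is an equivalence for $n\ge1$.
The telescope of the left side is $M\beta$ by Lemma \ref{lem:thom}.
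That of the right side is $\MGL$, by the acyclicity recalled above.
\end{proof}

\begin{corollary}\label{cor:fr}
There is a symmetric monoidal equivalence $\MS_S^\fr\simeq\Mod_{[\sL^\fr_+]}(\MS_S)$.
The $\Einf$-algebra $[\sL^\fr_+]$ is a product $\one\times N$, where $L_{\A^1}N=0$ and $N$ has the reduced suspension spectrum of $\A^1$ as a retract.
In particular, $N\ne0$ if $S$ is nonempty.
\end{corollary}
\begin{proof}
The $\Einf$-map $\sL^\fr\to K$ is null, so its Thom spectrum is $R=[\sL^\fr_+]$.
This gives the first assertion.
By Lemma \ref{lem:thom}, $R\simeq\colim_n[B_{n+}]$, where now $B_n$ is the vector bundle of all maps $\varphi\colon\cE\to\cF$ over $C_n=\Vect^\fr_n\times\Vect^\fr_n$.
By \eqref{eq:acyclic}, $\colim_n[C_{n+}]\simeq\one$.
Hence the augmentation $\epsilon\colon R\to\one$ is an $L_{\A^1}$-equivalence.

Let $e\colon\one\to R$ be the class of the complex $\cofib(0\colon\cO\to\cO)$ with its evident framing.
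Let $z_n\colon[C_{n+}]\to R$ be induced by the zero section.
The restriction of $z_{n+k}$ to $C_n$ is $e^kz_n$.
Consider the map $B_n\times\PP^1\to B_{n+1}$ given by
\[
	\lambda\varphi\oplus0\colon\cE\oplus\cO\to\cF(1)\oplus\cO(-n).
\]
By \ref{M2}, it shows that $e$ times the canonical map $[B_{n+}]\to R$ is homotopic to $ez_n\circ p$, where $p\colon B_n\to C_n$ is the projection.
Evaluating at the point $\id_\cO$ of $B_1$ gives $e=e^2$.

Let $x$ be a map from a compact object to $R$, and lift it to some $[B_{n+}]$.
After increasing $n$, the map $p\circ x$ is $\epsilon(x)$ times the base point.
Thus $ex=e^{n+1}\epsilon(x)=e\,\epsilon(x)$.
Since $\epsilon(e)=1$, the augmentation induces $R[e^{-1}]\simeq\one$.
So $R\simeq\one\times N$ with $N=R[(1-e)^{-1}]$, and $L_{\A^1}N=0$.

The framings trivialize $\det\cE$ and $\det\cF$.
Hence $\varphi\mapsto\det\varphi$ defines maps $B_n\to\A^1$, which are compatible with the transition maps.
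They give a retraction of the pointed map $(\A^1,1)\to B_1\to\colim_nB_n$ that sends $a$ to $a\colon\cO\to\cO$.
So $[(\A^1,1)]$ is a retract of the cofiber of the unit of $R$, which is $N$.
This object is nonzero over every residue field $k$ of $S$, because Hochschild homology over $k$ is a motivic spectrum which distinguishes $\A^1_k$ from $\Spec k$.
\end{proof}

The $\A^1$-invariant objects of $\MS_S^\beta$ form the $\infty$-category $\SH^\beta(S)$.
Under Theorem \ref{thm:main} they correspond to the modules over $L_{\A^1}M\beta$ in $\SH(S)$.
The two corollaries therefore give back the equivalences
\[
	\SH^\fet(S)\simeq\SH(S)\simeq\SH^\fr(S),\qquad\SH^\fsyn(S)\simeq\Mod_\MGL(\SH(S)).
\]
We close with a consequence for the $\infty$-category $\SH^{\mathrm{tr}}_{\mathrm{pbf}}(\mathrm{Sch}_S)$ of \cite{AIa}, whose objects are Zariski sheaves of spectra with finite quasi-smooth transfers satisfying the projective bundle formula.

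\begin{corollary}
Let $E\in\SH^{\mathrm{tr}}_{\mathrm{pbf}}(\mathrm{Sch}_S)$ satisfy Nisnevich descent.
Then the restriction of $E$ to $\Sm_S$ is represented by an $\MGL$-module in $\MS_S$, which is an $\Einf$-algebra over $\MGL$ if $E$ is an $\Einf$-algebra.
In particular, every multiplicative localizing invariant is represented by an $\Einf$-algebra over $\MGL$.
\end{corollary}
\begin{proof}
Let $\mathscr{D}$ be the Nisnevich localization of $\SH^{\mathrm{tr}}_{\mathrm{pbf}}(\mathrm{Sch}_S)$.
The symmetric monoidal functor $\Corr^\fsyn(\Sm_S)\to\mathscr{D}$ sends the pointed projective line to the unit.
It satisfies blowup excision, which follows from the projective bundle formula and Nisnevich descent by \cite[Lemma 3.3.5]{AIb} and \cite[Proposition 2.2]{AHIa}.
So it extends to a symmetric monoidal left adjoint $\MS_S^\fsyn\to\mathscr{D}$.
Apply its lax symmetric monoidal right adjoint and Corollary \ref{cor:mgl}.
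Localizing invariants satisfy Nisnevich descent, and the last assertion follows from \cite[Corollary 6.4]{AIa}.
\end{proof}

\begin{thebibliography}{EHKSYb}

\bibitem[AHIa]{AHIa} T.~Annala, M.~Hoyois, R.~Iwasa, \textit{Algebraic cobordism and a Conner--Floyd isomorphism for algebraic K-theory}, J. Amer. Math. Soc. 38 (2025), 243--289.

\bibitem[AHIb]{AHIb} T.~Annala, M.~Hoyois, R.~Iwasa, \textit{Atiyah duality for motivic spectra}, arXiv:2403.01561.

\bibitem[AIa]{AIa} T.~Annala, R.~Iwasa, \textit{Cohomology of the moduli stack of algebraic vector bundles}, Adv. Math. 409 (2022).

\bibitem[AIb]{AIb} T.~Annala, R.~Iwasa, \textit{Motivic spectra and universality of K-theory}, arXiv:2204.03434.

\bibitem[Bac]{Bac} T.~Bachmann, \textit{Motivic spectral Mackey functors}, preprint, 2022.

\bibitem[EHKSYa]{EHKSYa} E.~Elmanto, M.~Hoyois, A.~A.~Khan, V.~Sosnilo, M.~Yakerson, \textit{Motivic infinite loop spaces}, Camb. J. Math. 9 (2021).

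\bibitem[EHKSYb]{EHKSYb} E.~Elmanto, M.~Hoyois, A.~A.~Khan, V.~Sosnilo, M.~Yakerson, \textit{Modules over algebraic cobordism}, Forum Math. Pi 8 (2020).

\bibitem[GNP]{GNP} G.~Garkusha, A.~Neshitov, I.~Panin, \textit{Framed motives of relative motivic spheres}, Trans. Amer. Math. Soc. 374 (2021).

\bibitem[GP]{GP} G.~Garkusha, I.~Panin, \textit{Framed motives of algebraic varieties (after V.~Voevodsky)}, J. Amer. Math. Soc. 34 (2021).

\bibitem[HKR]{HKR} J.~Hekking, A.~A.~Khan, D.~Rydh, \textit{Deformation to the normal bundle and blow-ups via derived Weil restrictions}, arXiv:2511.19412.

\bibitem[HSS]{HSS} M.~Hovey, B.~Shipley, J.~Smith, \textit{Symmetric spectra}, J. Amer. Math. Soc. 13 (2000).

\bibitem[Hoy]{Hoy} M.~Hoyois, \textit{The localization theorem for framed motivic spaces}, Compos. Math. 157 (2021).

\bibitem[KR]{KR} A.~A.~Khan, D.~Rydh, \textit{Virtual Cartier divisors and blow-ups}, arXiv:1802.05702.

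\bibitem[HTT]{HTT} J.~Lurie, \textit{Higher Topos Theory}, Ann. of Math. Stud. 170, 2009.

\bibitem[SAG]{SAG} J.~Lurie, \textit{Spectral Algebraic Geometry}, 2018.

\bibitem[Qui]{Qui} D.~Quillen, \textit{Elementary proofs of some results of cobordism theory using Steenrod operations}, Adv. Math. 7 (1971).

\bibitem[Tan]{Tan} L.~Tang, \textit{The $\mathbf{P}^1$-motivic Gysin map}, arXiv:2604.24888.

\bibitem[Zha]{Zha} B.~Zhang, \textit{Categorical motivic spectra and categorical motives}, arXiv:2612.38636.

\end{thebibliography}

\end{document}
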